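\documentclass[12pt]{article}
\usepackage[letterpaper,top=2cm,bottom=2cm,left=3cm,right=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,indentfirst}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{claim}[thm]{Claim}
\newtheorem{thmintro}{Theorem}
\newtheorem{propintro}[thmintro]{Proposition}
\newtheorem{question}[thmintro]{Question}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{setup}[thm]{Setup}
\newtheorem{example}[thm]{Example}
\newtheorem{conj}[thm]{Conjecture}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\vol}{vol}
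\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\pr}{pr}

\title{The Poisson bracket conjecture for covers by symplectic balls and a volume bound for partitions of unity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove Polterovich's Poisson bracket conjecture for covers by symplectic balls on all closed symplectically aspherical manifolds, and on every closed symplectic manifold when the diameters of the balls are below a fixed threshold. The constant depends only on the dimension, and not on the degree of the cover. Both statements follow from a lower bound for the Poisson bracket invariant in terms of the volumes of the sets, which we prove by methods of systolic geometry. A topological assumption is necessary: simply connected rational or toric manifolds of dimension at least four have covers by balls of arbitrarily small capacity with arbitrarily small Poisson bracket invariant.
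\end{abstract}

\section{Introduction and results.}

The Poisson bracket invariant of an open cover is due to Polterovich \cite{Po12,Po14}, who used it to estimate the noise of quantum measurements that localize a particle in phase space. Let $(M^{2n},\omega)$ be a closed connected symplectic manifold and let $\cU=\{U_i\}_{i=1}^N$ be a finite open cover of $M$. For a smooth partition of unity $\cF=\{f_i\}$ with $\supp f_i\subset U_i$, set
\[
pb(\cF):=\max_{b,c\in[-1,1]^N}\Big\|\Big\{\sum_i b_if_i,\sum_j c_jf_j\Big\}\Big\|_{C^0},
\qquad pb(\cU):=\inf_\cF pb(\cF).
\]
Write $e(\cU)$ for the largest displacement energy of a member of $\cU$. The following uncertainty principle is known as the Poisson bracket conjecture.

\begin{conj}[Polterovich, \cite{Po14}]\label{conj:pb}
There is a constant $C=C(M,\omega)>0$ such that $pb(\cU)\geq C/e(\cU)$ for all finite open covers $\cU$ of $M$.
\end{conj}

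In dimensions greater than two, the known estimates in terms of symplectic size come from Floer theory, and they deteriorate as the sets overlap more. The method of Entov, Polterovich and Zapolsky \cite{EPZ} gives a bound of order $N^{-2}$, see \cite{Po12}. In various settings, locality properties of spectral invariants allow one to replace $N$ by the \emph{degree} $d(\cU)$, the largest number of closures $\overline U_j$ that meet a single $\overline U_i$ \cite{Po14,Se,Is,Ta,BT}. The model case is a cover by \emph{symplectic balls}, that is, by images of symplectic embeddings of open balls $B^{2n}(r_i)$. The number $\pi r_i^2$ is the \emph{capacity} of such a ball. For instance, suppose that $\dim M\leq 6$ and that each ball $U_i$ extends to a ball $\hat U_i$ whose radius is larger by a certain universal factor. Buhovsky and Tanny \cite{BT} deduced from their max-inequality that in this case
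\begin{equation}\label{eq:BT}
pb(\cU)\geq \frac{1}{2\, d(\hat\cU)^2\, \max_i \pi r_i^2}.
\end{equation}

The dependence on the degree has been expected to be superfluous (see, e.g., \cite{Se}), but it has been removed only on surfaces. There Conjecture~\ref{conj:pb} is a theorem of Buhovsky, Logunov and Tanny \cite{BLT}; see also Payette \cite{Pay} and Shi and Lu \cite{SL}. In higher dimensions, the only degree-free estimate known to us is $pb(\cU)\geq c/\epsilon^2$, for covers by sets of small Riemannian diameter $\epsilon$ \cite{BLT}. This estimate does not see the capacity, since a symplectic ball of tiny capacity can be very long.

Our first result proves the conjecture for covers by balls in every dimension, under any one of three topological assumptions. Following Gromov \cite{Gr}, we call $M$ \emph{essential} if the classifying map $M\to K(\pi_1(M),1)$ does not factor, up to homotopy, through a complex of dimension less than $\dim M$. All closed symplectic manifolds with $\omega|_{\pi_2(M)}=0$ are essential, and so are their blow-ups (see Section~\ref{sec:prelim}).

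\begin{thmintro}\label{thm:balls}
Let $\cU$ be a finite cover of a closed symplectic manifold $(M^{2n},\omega)$ by symplectic balls of capacities $\pi r_i^2$. Assume one of the following:
\begin{enumerate}[label=(\roman*)]
\item $M$ is essential; for example, $\omega|_{\pi_2(M)}=0$.
\item The balls have diameter less than $\delta_0$, where $\delta_0>0$ is a constant depending only on $M$ and a Riemannian metric on it.
\item Every non-empty intersection of members of $\cU$ is contractible.
\end{enumerate}
Then
\[
pb(\cU)\ \geq\ \frac{1}{230\,n^2\,\max_i\pi r_i^2}\ \geq\ \frac{1}{230\,n^2\,e(\cU)}.
\]
\end{thmintro}

In contrast with (\ref{eq:BT}), the degree does not appear, the balls need not extend to larger ones, and $M$ need not be semipositive. Theorem~\ref{thm:flexible} below shows that the conclusion is false, already on $\C P^2$, if all three assumptions are dropped.

\subsection{A volume bound for the Poisson bracket invariant.}

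Theorem~\ref{thm:balls} is a special case of an inequality for covers by arbitrary open sets, in which size is measured by volume. Its only hypothesis is the property that appears in Lebesgue's definition of dimension.

\begin{defin}
A finite open cover of a closed $m$-dimensional manifold is \emph{full} if, for each of its finite open refinements, some point lies in at least $m+1$ members of the refinement.
\end{defin}

For a cover $\cU$ of $(M^{2n},\omega)$ put
\[
v(\cU):=\sup_U\Big(\int_U\omega^n\Big)^{1/n},
\]
where $U$ runs over the connected components of the members of $\cU$. For a cover by symplectic balls, $v(\cU)=\max_i\pi r_i^2$.

\begin{thmintro}\label{thm:volume}
Every full cover $\cU$ of a closed symplectic manifold $(M^{2n},\omega)$ satisfies
\[
pb(\cU)\geq \frac{1}{230\,n^2\,v(\cU)}.
\]
\end{thmintro}

\begin{rem}
\begin{enumerate}[label=(\alph*)]
\item A cover of a surface that is not full admits a partition of unity with at most two non-zero functions near each point, after passing to a refinement. Such functions commute, so $pb(\cU)=0$. Since covers by displaceable sets have $pb(\cU)>0$ \cite{Po12}, on surfaces they are full. Moreover, $v(\cU)\leq e(\cU)$ on surfaces. Thus Theorem~\ref{thm:volume} contains, up to the constant, the two-dimensional case of Conjecture~\ref{conj:pb}. It also implies the bound of order $\epsilon^{-2}$ mentioned above.
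\item Suppose that $\cU$ is full and that no point lies in more than $L$ of its members. Then every subordinate partition of unity satisfies
\[
\max_{i,j}\|\{f_i,f_j\}\|_{C^0}\geq \frac{1}{230\,n^2\,L^2\,v(\cU)}.
\]
Repeating each set many times, as in \cite{BLT}, shows that the power of $L$ is optimal. The corresponding bound of \cite{EPZ}, for displaceable covers, has order $N^{-3}$.
\item We do not claim that the dependence on $n$ is optimal.
\end{enumerate}
\end{rem}

Theorem~\ref{thm:volume} is deduced in Section~\ref{sec:jacobians}, by means of the Blaschke--Santal\'o inequality, from a statement that involves no symplectic form. For $I=\{i_1<\dots<i_j\}$ write $df_I:=df_{i_1}\wedge\dots\wedge df_{i_j}$.

\begin{propintro}\label{prop:jacobian}
Let $\{f_i\}$ be a partition of unity subordinate to a full cover $\{U_i\}$ of a closed $m$-dimensional manifold. Then
\[
\max_i\ \sum_{|I|=m}\int_{U_i}|df_I|\ \geq\ \frac{1}{2\cdot 6^m\,(m!)^2}.
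\]
\end{propintro}

Proposition~\ref{prop:jacobian} is an analogue, for partitions of unity, of Guth's theorem that a Riemannian manifold with large Urysohn width contains a ball of large volume \cite{Gu}. We prove it in Section~\ref{sec:separating} with the almost minimal separating sets of Papasoglu \cite{Pap}, in the form used by Nabutovsky \cite{Na}. Their argument compares a separating set with metric spheres. This does not suffice here, because a ball in the metric defined by $\{f_i\}$ need not lie in any member of the cover. We therefore intersect the balls with superlevel sets of the $f_i$ and average over these sets. On surfaces, a similar averaging appears in \cite{BLT,Pay}.

\subsection{Simply connected manifolds.}

Recall that $(M,\omega)$ is \emph{rational} if the group $\omega(\pi_2(M))\subset\R$ is discrete.

\begin{thmintro}\label{thm:flexible}
Let $(M,\omega)$ be a closed simply connected symplectic manifold of dimension at least $4$, which is either rational or toric. For every non-empty open set $B\subset M$ and every $\epsilon>0$ there is a finite cover $\cU$ of $M$ by images of $B$ under Hamiltonian diffeomorphisms, such that $pb(\cU)<\epsilon$.
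\end{thmintro}

\begin{example}
Let $M$ be $\C P^2$, or $S^2\times S^2$ with factors of any areas, and let $B$ be a very small concentric ball inside a fixed symplectic ball. The covers given by Theorem~\ref{thm:flexible} satisfy the assumptions of (\ref{eq:BT}). Hence on these manifolds the factor $d(\hat\cU)^2$ in (\ref{eq:BT}) cannot be replaced by a constant, and Conjecture~\ref{conj:pb} requires an additional hypothesis even for balls. On a symplectic torus, or on any blow-up of it, this factor can be replaced by a constant, by Theorem~\ref{thm:balls}.
\end{example}

Theorem~\ref{thm:flexible} is proved in Section~\ref{sec:flexible}. We show that a thin neighborhood of an isotropic complex can be moved into $B$ after subsets of codimension at least two are cut out. Averaging over the position of the cuts makes their effect on Poisson brackets negligible. That the removal of a thin set can drastically reduce symplectic size is the barrier phenomenon found by Biran \cite{Bi}, see also \cite{HHO,OS}.

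\subsection{Application to the invariant of Lalonde and Payette.}

Let $pb_M(a)$ be the infimum of $pb(\cU)$ over all finite covers of $M$ by symplectic balls of capacity $a$. Lalonde and Payette \cite{LP} studied this function and pointed out that its positivity was unknown beyond surfaces. If $M$ is essential, Theorem~\ref{thm:balls} determines its order of growth:
\[
\frac{1}{230\,n^2\,a}\leq pb_M(a)\leq \frac{C_M}{a}\qquad\text{for all small }a.
\]
The upper bound is the standard one, given by round balls centered at lattice points in finitely many Darboux charts. On the manifolds of Theorem~\ref{thm:flexible}, the function $pb_M$ vanishes identically. We do not settle the remaining cases.

\begin{question}
Suppose that $\dim M\geq4$ and $\liminf_{a\to0}a\cdot pb_M(a)>0$. Must $M$ be essential?
\end{question}

\section{Preliminaries}\label{sec:prelim}

We collect here the topological facts and the classical results on which the proofs rely.

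\subsection{Hamiltonian flows and displacement energy.}
The Hamiltonian vector field of $H$ is given by $\omega(X_H,\cdot)=-dH$, and its flow is denoted by $\varphi_H^t$. The displacement energy $e(U)\in[0,\infty]$ is the infimum of $\int_0^1(\max H_t-\min H_t)\,dt$ over all $H$ with $\varphi^1_H(U)\cap U=\emptyset$. By the sharp energy-capacity inequality \cite{Us}, a symplectic ball $U$ of capacity $\pi r^2$ in a closed symplectic manifold satisfies
\begin{equation}\label{eq:energy_capacity}
e(U)\geq \pi r^2.
\end{equation}

\subsection{Essential manifolds and full covers.}
If $\omega|_{\pi_2(M)}=0$, then by Hopf's exact sequence $[\omega]$ is pulled back from $K(\pi_1(M),1)$. Hence so is the non-zero class $[\omega]^n$, and $M$ is essential. The same reasoning applies to any closed oriented manifold with a map of non-zero degree to such an $M$, in particular to a blow-up of $M$.

The \emph{multiplicity} of a cover is the largest number of its members having a common point. Note that a refinement of a full cover is full.

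\begin{lemma}\label{lem:full}
Let $M$ be a closed connected Riemannian manifold of dimension $m$. There is $\delta_0>0$ such that a finite open cover $\cU$ of $M$ is full in each of the following cases:
\begin{enumerate}[label=(\roman*)]
\item $M$ is essential, and every loop lying in a member of $\cU$ is contractible in $M$.
\item The members of $\cU$ have diameter less than $\delta_0$.
\item Every non-empty intersection of members of $\cU$ is contractible.
\end{enumerate}
\end{lemma}
\begin{proof}
By Lebesgue's covering theorem, $M$ has a full cover. Let $\delta_0$ be a Lebesgue number of this cover. In case (ii), $\cU$ refines it and is therefore full. In the other two cases, suppose that $\cU$ has a finite open refinement $\cV$ of multiplicity at most $m$.

In case (i), each $V\in\cV$ lifts to the universal cover $\widetilde M$. The translates of these lifts by $\Gamma:=\pi_1(M)$ form a cover of $\widetilde M$ whose nerve $Q$ has dimension at most $m-1$. Distinct translates of one lift are disjoint, so $\Gamma$ permutes the simplices of $Q$ freely. Lifting a partition of unity subordinate to $\cV$ gives an equivariant map $\widetilde M\to Q$. Thus the covering $\widetilde M\to M$ is pulled back from $Q\to Q/\Gamma$, and its classifying map factors up to homotopy through $Q/\Gamma$. This contradicts essentiality.

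In case (iii), the canonical map from $M$ to the nerve of $\cU$ is a homotopy equivalence, by the nerve theorem. It factors up to homotopy through the nerve of $\cV$, which has dimension at most $m-1$. This is impossible, as $H_m(M;\mathbb Z_2)\neq0$.
\end{proof}

\subsection{Convex bodies.}
We need two facts, for which we refer to \cite{Sch}. First, for $\xi_1,\dots,\xi_N\in\R^{2n}$, the zonotope $Z=\{\sum_i b_i\xi_i: b\in[-1,1]^N\}$ has volume
\begin{equation}\label{eq:zonotope}
\vol Z=2^{2n}\sum_{i_1<\dots<i_{2n}}|\det(\xi_{i_1},\dots,\xi_{i_{2n}})|.
\end{equation}
Second, if $Z=-Z\subset\R^{2n}$ is a convex body and $Z^\circ$ is its polar body, then the Blaschke--Santal\'o inequality holds:
\begin{equation}\label{eq:santalo}
\vol Z\cdot\vol Z^\circ\leq (\pi^n/n!)^2.
\end{equation}

\subsection{Polarizations.}
The next result is used only for Theorem~\ref{thm:flexible}. It is Giroux's refinement of Donaldson's construction of symplectic hypersurfaces, and it extends Biran's decomposition of K\"ahler manifolds \cite{Bi}.

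\begin{thm}[{\cite[Theorem 3 and Corollaries 5, 9]{Gi}}]\label{thm:giroux}
Let $(M,\omega)$ be a closed symplectic manifold of positive dimension with integral periods. There are a closed symplectic submanifold $D$ of codimension $2$ and a compact set $\Delta\subset M\setminus D$ such that:
\begin{enumerate}[label=(\alph*)]
\item $M\setminus D$ is the interior of a Weinstein domain with skeleton $\Delta$.
\item $M\setminus\Delta$ is a standard symplectic disc bundle over $D$.
\end{enumerate}
\end{thm}

Let us spell out what we use. In (a), the Liouville vector field $Y$ constructed in \cite{Gi} satisfies $d\phi(Y)\geq c(|Y|^2+|d\phi|^2)$ for a Morse function $\phi$ and some $c>0$. The skeleton $\Delta$ is the union of the stable manifolds of the finitely many zeros of $Y$, and these are embedded isotropic copies of Euclidean spaces. In (b), there are a projection $\pr:M\setminus\Delta\to D$ and a smooth proper function $s:M\setminus\Delta\to(0,1]$ with $s^{-1}(1)=D$. The set $\{0<s<1\}$ is the product of $(0,1)$ with a circle bundle over $D$. On it,
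\[
\omega=ds\wedge\alpha+s\cdot\pr^*(\omega|_D),
\]
where $\alpha$ is a constant multiple of a connection form. Consequently, for functions $F,G$ on $D$,
\begin{equation}\label{eq:disc_bundle}
\{s,\pr^*F\}=0,\qquad \{\pr^*F,\pr^*G\}=s^{-1}\pr^*\{F,G\}.
\end{equation}

\section{Poisson brackets and Jacobians}\label{sec:jacobians}

This short section derives Theorems~\ref{thm:balls} and~\ref{thm:volume} from Proposition~\ref{prop:jacobian}. The link is a pointwise estimate.

\begin{claim}\label{clm:pointwise}
For every partition of unity $\cF=\{f_i\}$ on $(M^{2n},\omega)$, the following inequality of densities holds:
\[
\sum_{|I|=2n}|df_I|\ \leq\ \frac{1}{(n!)^2}\Big(\frac{\pi}{4}\,pb(\cF)\Big)^n\,|\omega^n|.
\]
\end{claim}
\begin{proof}
Put $p:=pb(\cF)$ and fix $x\in M$. Identify $T^*_xM$ with $\R^{2n}$ using Darboux coordinates, and let $\xi_i:=df_i(x)$. Then $|\{F,G\}(x)|=|\langle J\,dF(x),dG(x)\rangle|$, where $J$ is the standard complex structure. Let $Z$ be the zonotope generated by the $\xi_i$. By (\ref{eq:zonotope}), at the point $x$ we have
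\[
\sum_{|I|=2n}|df_I|=4^{-n}\vol Z\cdot\frac{|\omega^n|}{n!}.
\]
We may assume that $Z$ has non-empty interior. By the definition of $p$, we have $|\langle J\xi,\eta\rangle|\leq p$ for all $\xi,\eta\in Z$. In other words, $JZ\subset p\,Z^\circ$. Since $J$ preserves volume, (\ref{eq:santalo}) gives
\[
(\vol Z)^2\leq p^{2n}\vol Z\cdot\vol Z^\circ\leq p^{2n}(\pi^n/n!)^2.
\]
Thus $\vol Z\leq(\pi p)^n/n!$, and the claim follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:volume}]
Let $\cF=\{f_i\}$ be subordinate to $\cU$. Only finitely many components of $U_i$ meet $\supp f_i$. These components, taken over all $i$, form a refinement of $\cU$, which is again full. The restrictions of the $f_i$ to them, extended by zero, form a subordinate partition of unity. Its density $\sum_I|df_I|$ is the same as that of $\cF$, because near any point at most one piece of each $f_i$ is non-zero. Proposition~\ref{prop:jacobian} and Claim~\ref{clm:pointwise} therefore yield
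\[
\frac{1}{2\cdot 36^{n}\,((2n)!)^2}\leq \frac{1}{(n!)^2}\Big(\frac{\pi}{4}\,pb(\cF)\,v(\cU)\Big)^n.
\]
Using $(2n)!/n!\leq(2n)^n$ and $2^{1/n}\leq2$, we obtain
\[
pb(\cF)\,v(\cU)\geq\frac{4}{\pi}\cdot\frac{1}{2\cdot36\cdot4n^2}=\frac{1}{72\pi n^2}>\frac{1}{230\,n^2}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:balls}]
Balls are simply connected, so in each of the three cases $\cU$ is full by Lemma~\ref{lem:full}. A symplectic ball $U$ of capacity $\pi r^2$ has $\int_U\omega^n=(\pi r^2)^n$. The first inequality now follows from Theorem~\ref{thm:volume}, and the second from (\ref{eq:energy_capacity}).
\end{proof}

\section{Almost minimal separating sets}\label{sec:separating}

We now prove Proposition~\ref{prop:jacobian}. The plan is to cut $M$ into pieces subordinate to the cover along a hypersurface of almost minimal measure, then to cut this hypersurface in the same way, and so on. Fullness guarantees that a point survives all $m$ steps. Around this point, minimality turns a lower bound for the measure in one dimension into a lower bound in the next.

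\begin{setup}
In this section $M$ is a closed manifold of dimension $m\geq1$ with an auxiliary Riemannian metric, $\cU=\{U_i\}_{i=1}^N$ is a full cover, and $\{f_i\}$ is a subordinate partition of unity.
\begin{enumerate}
\item Let $A$ be a Borel set contained in a finite union of $j$-dimensional submanifolds, not necessarily closed. The tangent spaces of two such submanifolds agree almost everywhere on their intersection, with respect to the $j$-dimensional Hausdorff measure. Hence $\int_A|\lambda|$ is well defined for every $j$-form $\lambda$ on $M$. We put
\[
\mu_j(A):=\sum_{|I|=j}\int_A|df_I|\quad(j\geq1),\qquad \mu_0(A):=\#A.
\]
\item A \emph{$j$-set} is a compact, possibly empty, set $Z$ that is contained in a finite union of $j$-dimensional submanifolds and has $\mu_j(Z)<\infty$. Compact subsets and finite unions of $j$-sets are $j$-sets.
\item For $x\in M$ define a continuous function $\rho_x:M\to[0,1]$ by
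\begin{equation}\label{eq:rho}
\rho_x(y):=\sum_i\max\{f_i(x)-f_i(y),0\}=1-\sum_i\min\{f_i(x),f_i(y)\}.
\end{equation}
\end{enumerate}
\end{setup}

\begin{lemma}[Slicing]\label{lem:slicing}
Let $Z$ be a $j$-set with $j\geq1$, and let $x\in M$. For almost every $t$, the sets $Z\cap\{f_i=t\}$ and $Z\cap\{\rho_x=t\}$ are $(j-1)$-sets. For every Borel set $A\subset Z$,
\begin{align}
\sum_i\int_\R\mu_{j-1}(A\cap\{f_i=t\})\,dt&=j\,\mu_j(A),\label{eq:slice_f}\\
\int_\R\mu_{j-1}(A\cap\{\rho_x=t\})\,dt&\leq j\,\mu_j(A).\label{eq:slice_rho}
\end{align}
\end{lemma}
\begin{proof}
Let $g$ be a smooth function on $M$. By Sard's theorem, for almost every $t$ the set $Z\cap\{g=t\}$ lies in a finite union of $(j-1)$-dimensional submanifolds. Split $A$ into disjoint Borel pieces, each lying in a single $j$-dimensional submanifold. The coarea formula on these submanifolds gives
\begin{equation}\label{eq:coarea}
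\int_\R\mu_{j-1}(A\cap\{g=t\})\,dt=\sum_{|I|=j-1}\int_A|dg\wedge df_I|.
\end{equation}
Take $g=f_i$ and sum over $i$. Every set of $j$ indices arises from exactly $j$ pairs $(i,I)$, which proves (\ref{eq:slice_f}).

For $S\subset\{1,\dots,N\}$, let $A_S$ be the set of $y\in A$ with $\{i:f_i(y)<f_i(x)\}=S$. These sets partition $A$. On $A_S$ the function $\rho_x$ coincides with the smooth function $g_S:=\sum_{i\in S}(f_i(x)-f_i)$, and $|dg_S\wedge df_I|\leq\sum_i|df_i\wedge df_I|$. Applying (\ref{eq:coarea}) to $g_S$ and $A_S$ and summing over $S$ proves (\ref{eq:slice_rho}).

Finally, $\{\rho_x=t\}\subset\bigcup_S\{g_S=t\}$, and almost all slices of $Z$ have finite measure by (\ref{eq:slice_f}) and (\ref{eq:slice_rho}). This proves the first assertion.
\end{proof}

\begin{defin}
Let $Z'\subset Z$ be compact subsets of $M$. We say that $Z'$ \emph{separates} $Z$ if $Z\setminus Z'=W_1\sqcup\dots\sqcup W_N$, where each $W_i$ is open in $Z$ and is contained in $U_i$.
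\end{defin}

\begin{lemma}\label{lem:separation}
\begin{enumerate}[label=(\alph*)]
\item Every $j$-set with $j\geq1$ is separated by some $(j-1)$-set.
\item Suppose that $Z'$ separates $Z$. Let $\Omega$ be an open subset of some $U_i$, and let $\Sigma$ be a compact set with $Z\cap\partial\Omega\subset\Sigma\subset Z$. Then $(Z'\setminus\Omega)\cup\Sigma$ separates $Z$.
\item If $M=Z_m\supset Z_{m-1}\supset\dots\supset Z_0$ and each $Z_{j-1}$ separates $Z_j$, then $Z_0\neq\emptyset$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) Given a $j$-set $Z$, use Lemma~\ref{lem:slicing} to choose $t\in(0,1/N)$ for which $Z':=Z\cap\bigcup_i\{f_i=t\}$ is a $(j-1)$-set. At every point some $f_i$ exceeds $t$. Take $W_i$ to be the set of points of $Z\setminus Z'$ at which $i$ is the first index with $f_i>t$.

(b) Let $W_1,\dots,W_N$ be the sets associated with $Z'$. Replace $W_k$ by $W_k\setminus(\overline\Omega\cup\Sigma)$ for $k\neq i$, and replace $W_i$ by $(W_i\cup(Z\cap\Omega))\setminus\Sigma$. The new sets are disjoint and open in $Z$. Since $Z\cap\partial\Omega\subset\Sigma$, their union is the complement of $(Z'\setminus\Omega)\cup\Sigma$ in $Z$.

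(c) Fix $j$ and write $Z_j\setminus Z_{j-1}=W_1\sqcup\dots\sqcup W_N$. With the convention $\dist(y,\emptyset)=\infty$, the sets
\[
\Big\{y\in U_i:\ \dist(y,W_i)<\dist\Big(y,\bigcup_{k\neq i}W_k\Big)\Big\},\qquad i=1,\dots,N,
\]
are open in $M$, pairwise disjoint, and cover $Z_j\setminus Z_{j-1}$. If $Z_0$ were empty, these families for $j=1,\dots,m$ would together form a refinement of $\cU$ of multiplicity at most $m$. This contradicts fullness.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:jacobian}]
Fix $\epsilon>0$ and put $Z_m:=M$. For $j=m,\dots,1$, choose a $(j-1)$-set $Z_{j-1}$ separating $Z_j$, such that $\mu_{j-1}(Z_{j-1})$ is within $\epsilon$ of the infimum over all such sets. By Lemma~\ref{lem:separation} this is possible, and there is a point $x\in Z_0$. Write $\rho:=\rho_x$ and
\[
V_j(r):=\mu_j(Z_j\cap\{\rho<r\}),\qquad A_j(r):=\mu_{j-1}(Z_j\cap\{\rho=r\}).
\]
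Since $\rho(x)=0$, we have $V_0(r)\geq1$ for all $r>0$.

\begin{enumerate}
\item \underline{Comparison}: Fix $j\geq1$ and an index $i$. For $t>0$ and $0<r<1/2$, consider
\[
\Omega:=\{f_i>t\}\cap\{\rho<r\}\subset U_i,\qquad
\Sigma:=Z_j\cap\big(\{f_i=t,\ \rho\leq r\}\cup\{\rho=r\}\big).
\]
For almost all $t$ and $r$, $\Sigma$ is a $(j-1)$-set by Lemma~\ref{lem:slicing}. By Lemma~\ref{lem:separation}(b), $(Z_{j-1}\setminus\Omega)\cup\Sigma$ is then a $(j-1)$-set separating $Z_j$. The choice of $Z_{j-1}$ implies that $\mu_{j-1}(Z_{j-1}\cap\Omega)\leq\mu_{j-1}(\Sigma)+\epsilon$, that is,
\begin{equation}\label{eq:comparison}
\begin{split}
\mu_{j-1}(Z_{j-1}\cap\{f_i>t,\ \rho<r\})\leq{}&\mu_{j-1}(Z_j\cap\{f_i=t,\ \rho<r\})\\
&+A_j(r)+\epsilon.
\end{split}
\end{equation}

\item \underline{Averaging}: Integrate (\ref{eq:comparison}) over $t\in(0,f_i(x))$ and sum over $i$. The total length of these intervals is $1$. By Fubini's theorem and (\ref{eq:rho}), the left-hand side becomes
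\[
\int_{Z_{j-1}\cap\{\rho<r\}}\sum_i\min\{f_i(x),f_i(y)\}\,d\mu_{j-1}(y)\ \geq\ \tfrac12V_{j-1}(r).
\]
By (\ref{eq:slice_f}), the first term on the right contributes at most $jV_j(r)$. Hence, for almost every $r\in(0,1/2)$,
\[
\tfrac12V_{j-1}(r)\leq jV_j(r)+A_j(r)+\epsilon.
\]
Now integrate over $r\in(0,R)$, where $R\leq1/2$. The function $V_j$ is non-decreasing, and $\int_0^RA_j\leq jV_j(R)$ by (\ref{eq:slice_rho}). We get $\frac12\int_0^RV_{j-1}\leq\frac32jV_j(R)+\frac\epsilon2$, or
\begin{equation}\label{eq:recursion}
V_j(R)\geq\frac{1}{3j}\Big(\int_0^RV_{j-1}(r)\,dr-\epsilon\Big).
\end{equation}
Starting from $V_0\geq1$, induction on $j$ using (\ref{eq:recursion}) gives
\begin{equation}\label{eq:growth}
V_j(R)\geq\frac{R^j}{3^j\,(j!)^2}-\epsilon\qquad\text{for all }0<R\leq\tfrac12.
\end{equation}

\item \underline{Passing to a member of the cover}: The function $y\mapsto\min\{f_i(x),f_i(y)\}$ is at most $f_i(x)$ and vanishes outside $U_i$. Therefore
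\[
\max_i\mu_m(U_i)\geq\sum_if_i(x)\,\mu_m(U_i)\geq\int_M(1-\rho)\,d\mu_m\geq\tfrac12V_m(\tfrac12).
\]
By (\ref{eq:growth}), the last quantity is at least $\frac12\big(6^{-m}(m!)^{-2}-\epsilon\big)$. Since $\epsilon$ is arbitrary, the proposition follows.\qedhere
\end{enumerate}
\end{proof}

\section{Almost commuting covers of simply connected manifolds}\label{sec:flexible}

It remains to prove Theorem~\ref{thm:flexible}. Fix a closed simply connected symplectic manifold $(M^{2n},\omega)$ with $n\geq2$, a compatible Riemannian metric, and a non-empty open set $B\subset M$.

\begin{defin}\label{def:soft}
A compact set $K\subset M$ is \emph{soft} if for every $\delta>0$ there are finitely many smooth functions $g_j\geq0$ on $M$, each supported in a Hamiltonian image of $B$, such that
\[
\Big|1-\sum_jg_j\Big|+\sum_j|dg_j|\leq\delta\qquad\text{on }K.
\]
An open set is \emph{soft} if all of its compact subsets are soft.
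\end{defin}

Hamiltonian diffeomorphisms preserve softness. The set $B$ is soft, since a single cut-off function suffices.

\begin{defin}
A \emph{graph} in $M$ is a disjoint union of finitely many points (vertices) and finitely many edges. An edge is the image of a smooth embedding $\R\to M$ that converges to vertices at $\pm\infty$. An \emph{isotropic complex} is a disjoint union $G\sqcup C_1\sqcup\dots\sqcup C_l$ of a graph and $l\geq0$ \emph{cells}, with the following two properties. Each cell is an embedded isotropic submanifold diffeomorphic to some $\R^k$ with $k\geq2$. Each partial union $G\cup C_1\cup\dots\cup C_j$ is compact.
\end{defin}

The construction has two ingredients. The first is the heart of the matter.

\begin{prop}\label{prop:soft}
Every isotropic complex in $M$ has a soft open neighborhood.
\end{prop}

To state the second, define the \emph{fiber} through $x$ of a family $\cA$ of functions to be the set $\{y:F(y)=F(x)\text{ for all }F\in\cA\}$.

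\begin{lemma}\label{lem:family}
On a closed symplectic manifold that is toric or has integral periods, there is a family of pairwise Poisson commuting smooth functions, all of whose fibers are isotropic complexes.
\end{lemma}

We first show that these two statements imply the theorem.

\begin{proof}[Proof of Theorem~\ref{thm:flexible}]
If $M$ is rational then, by the Hurewicz theorem, a positive multiple of $\omega$ has integral periods. So in both cases Lemma~\ref{lem:family} provides a commuting family $\cA$.

Let $x\in M$, and let $O$ be a soft neighborhood of the fiber through $x$. By compactness of $M\setminus O$, there are $F_1,\dots,F_l\in\cA$ such that $\sum_k(F_k-F_k(x))^2$ is positive on $M\setminus O$. Composing this sum with a bump function gives a non-negative function that is positive at $x$ and supported in $O$. Choose finitely many such functions with positive sum, and divide them by this sum. The result is a Poisson commuting partition of unity $\{h_\alpha\}$ whose supports are soft. Put $L:=\max_M\sum_\alpha|dh_\alpha|$.

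Given $0<\delta\leq1/2$, take functions $g_{\alpha j}$ as in Definition~\ref{def:soft} for $K=\supp h_\alpha$. Near this set define $\tilde g_{\alpha j}:=g_{\alpha j}/\sum_kg_{\alpha k}$. Then $\sum_j\tilde g_{\alpha j}=1$ and $\sum_j|d\tilde g_{\alpha j}|\leq4\delta$ on $\supp h_\alpha$. The functions $f_{\alpha j}:=h_\alpha\tilde g_{\alpha j}$, extended by zero, form a partition of unity $\cF$. It is subordinate to a finite cover by Hamiltonian images of $B$. For coefficients $b_{\alpha j}\in[-1,1]$, at each point of $M$ we have
\[
d\Big(\sum_{\alpha,j}b_{\alpha j}f_{\alpha j}\Big)=\sum_\alpha \bar b_\alpha\,dh_\alpha+\zeta,
\qquad\text{with }|\bar b_\alpha|\leq1\text{ and }|\zeta|\leq4\delta.
\]
Since the $h_\alpha$ commute, $pb(\cF)\leq8L\delta+16\delta^2$. The number $L$ does not depend on $\delta$, so this is less than $\epsilon$ when $\delta$ is small.
\end{proof}

The proof of Proposition~\ref{prop:soft} uses three lemmas. The first says that softness is blind to sets of codimension two.

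\begin{lemma}[Averaging]\label{lem:averaging}
Let $W\subset M$ be open, and let $S$ be a compact subset of a submanifold of codimension at least $2$. If $W\setminus S$ is soft, then $W$ is soft.
\end{lemma}
\begin{proof}
Fix a compact set $K\subset W$ and $0<\delta<1$. Choose functions $H_1,\dots,H_l$ whose Hamiltonian vector fields span every tangent space of $M$. For $t\in\R^l$ put $\psi_t:=\varphi_{H_1}^{t_1}\circ\dots\circ\varphi_{H_l}^{t_l}$. Take a closed cube $T$ centered at $0\in\R^l$, so small that $\psi_t(K)\subset W$ for $t\in T$ and that $t\mapsto\psi_t(x)$ is a submersion near $T$ for every $x\in M$. By compactness, these submersions push the normalized Lebesgue measure $dt$ on $T$ forward to measures with uniformly bounded densities. The differentials of the maps $\psi_t$, $t\in T$, are uniformly bounded as well. Hence there is a constant $C$ such that, for every smooth $\beta:M\to[0,1]$ and every $x\in M$,
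\begin{equation}\label{eq:average}
\int_T\big(1-\beta\circ\psi_t+|d(\beta\circ\psi_t)|\big)(x)\,dt\leq C\int_M\big(1-\beta+|d\beta|\big)\,\omega^n.
\end{equation}

Let $\beta$ vanish near $S$, equal $1$ outside the $r$-neighborhood of $S$, and satisfy $|d\beta|=O(1/r)$. This neighborhood has volume $O(r^2)$, so the right-hand side of (\ref{eq:average}) is $O(r)$. Fix $r$ for which it is less than $\delta/2$. The integrand on the left is continuous on $T\times M$, so its Riemann sums converge uniformly in $x$. We thus find $t^1,\dots,t^L\in T$ such that the functions $\beta_k:=\beta\circ\psi_{t^k}$ satisfy
\[
\frac1L\sum_{k=1}^L\big(1-\beta_k+|d\beta_k|\big)\leq\delta\qquad\text{on }M.
\]

The compact set $K_k:=K\cap\supp\beta_k$ is mapped by $\psi_{t^k}$ into $W\setminus S$, and is therefore soft. Take functions $g_{kj}$ as in Definition~\ref{def:soft} for $K_k$ and $\delta$, and set $g'_{kj}:=\beta_kg_{kj}/L$. Both $\beta_k$ and $d\beta_k$ vanish on $K\setminus K_k$. Hence on $K$,
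\[
\Big|1-\sum_{k,j}g'_{kj}\Big|+\sum_{k,j}|dg'_{kj}|
\leq\frac1L\sum_k\big(1-\beta_k+(1+\delta)|d\beta_k|+\delta\beta_k\big)\leq3\delta.\qedhere
\]
\end{proof}

\begin{lemma}[Adding a cell]\label{lem:cell}
Let $X'\subset X$ be compact subsets of $M$ such that $C:=X\setminus X'$ is an embedded isotropic submanifold diffeomorphic to $\R^k$, with $k\geq2$. If $X'$ has a soft open neighborhood, then so does $X$.
\end{lemma}
\begin{proof}
In this proof $|\cdot|$ denotes the maximum norm in coordinates. Let $O\supset X'$ be soft and open. Since $X\setminus O$ is a compact subset of $C$, there are coordinates $q\in\R^k$ on $C$ with $X\setminus O\subset\{|q|<1\}$. The symplectic normal bundle of $C$ is trivial. By Weinstein's isotropic neighborhood theorem, for small $\eta>0$ the coordinates $q$ extend to Darboux coordinates on an open set
\[
P=\{(q,p,z)\in\R^k\times\R^k\times\R^{2n-2k}:\ |q|<4,\ |p|<\eta,\ |z|<\eta\},
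\]
with $p$ conjugate to $q$. Decreasing $\eta$, we may assume that
\[
X\cap P=\{p=0,\ z=0\}\qquad\text{and}\qquad P\cap\{|q|\geq1\}\subset O.
\]
Fix $w>0$ with $(5+4k)w<\eta/4$, and define
\begin{gather*}
P':=\{|q|\leq3,\ |p|\leq\eta/2,\ |z|\leq\eta/2\},\qquad S:=P'\cap\{q=0\},\\
W:=(O\setminus P')\cup\{|q|<4,\ |p|<w,\ |z|<w\}.
\end{gather*}
Then $W$ is an open neighborhood of $X$, and $S$ lies in a submanifold of codimension $k\geq2$. By Lemma~\ref{lem:averaging}, it suffices to move an arbitrary compact set $K\subset W\setminus S$ into $O$ by a Hamiltonian diffeomorphism.

Pick $\delta>0$ such that $|q|>\delta$ on $K\cap P'$, and choose smooth functions as follows:
\begin{itemize}
\item $\sigma:\R\to[-1,1]$, with $\sigma(t)=\operatorname{sign}t$ for $|t|\geq\delta$;
\item $\tau:\R\to[-2w,2w]$, with $\tau(t)=t$ for $|t|\leq w$, $\tau(t)=0$ for $|t|\geq5w$, and $|\tau'|\leq1$;
\item $\chi:\R^k\to[0,1]$, equal to $1$ on $\{|q|\leq2\}$, supported in $\{|q|\leq3\}$, with $|\partial_i\chi|\leq2$;
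\item $\theta(p,z)$, equal to $1$ on $\{|p|,|z|\leq\eta/4\}$ and supported in $\{|p|,|z|\leq\eta/2\}$.
\end{itemize}
The Hamiltonian
\[
H:=\chi(q)\,\theta(p,z)\sum_{i=1}^k\sigma(q_i)\,\tau(p_i)
\]
is supported in $P'$. Its flow fixes the points of $K\setminus P'$, and these lie in $O$.

Consider a trajectory, for times in $[0,1]$, that starts in $K\cap P'$. It stays in $P'$, and initially $|p|,|z|<w$. As long as $|p|,|z|<\eta/4$, it satisfies $\dot z=0$ and
\[
\dot q_i=\chi\,\sigma(q_i)\,\tau'(p_i),\qquad
\dot p_i=-\chi\,\sigma'(q_i)\,\tau(p_i)-\partial_i\chi\sum_j\sigma(q_j)\,\tau(p_j).
\]
Whenever $|p_i|\geq5w$, the first term of $\dot p_i$ vanishes and $|\dot p_i|\leq4kw$. Hence $|p|\leq(5+4k)w<\eta/4$ up to time $1$, and the equations above hold throughout. In particular, $|\dot q_i|\leq1$. There are two possibilities.
\begin{enumerate}
\item \underline{$|q|\geq2$ at some time}: Then $|q|\geq1$ at time $1$, by the bound on $\dot q$.
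\item \underline{$|q|<2$ at all times}: Then $\chi=1$ near the trajectory, and the pairs $(q_i,p_i)$ evolve independently. Choose $i$ with $|q_i(0)|>\delta$. For this index, $p_i$ is constant and $|q_i(t)|=|q_i(0)|+t$. Again $|q|\geq1$ at time $1$.
\end{enumerate}
In both cases the trajectory ends in $P\cap\{|q|\geq1\}\subset O$. Thus $\varphi^1_H(K)\subset O$.
\end{proof}

The third lemma is a form of Gromov's $h$-principle for subcritical isotropic embeddings, for which we give a direct proof. This is where simple connectivity enters.

\begin{lemma}\label{lem:graph}
Every graph $G\subset M$ can be moved into $B$ by a Hamiltonian diffeomorphism.
\end{lemma}
\begin{proof}
Choose concentric round open balls $B_1\Subset B_2\subset B$ in a Darboux chart with coordinate $z\in\C^n$. Hamiltonian diffeomorphisms act transitively on finite tuples of distinct points, so we may assume that all vertices lie in $B_1$. By Sard's theorem, after slightly changing the radius of $B_1$, the edges are transverse to $\partial B_1$. Then $G\setminus B_1$ is the image of an embedding $\gamma_0:A\to M$, where $A$ is a finite disjoint union of closed intervals and $\gamma_0^{-1}(\overline{B}_1)=\partial A$.

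Since $n\geq2$, a small Hamiltonian perturbation of $G$ places the endpoints $\gamma_0(y)$, $y\in\partial A$, on distinct Hopf circles of $\partial B_1$. For each $y\in\partial A$ choose a smooth function $u_y$ on $M$ that equals $1$ near $\gamma_0(y)$, vanishes near the other endpoints, and near $\partial B_1$ depends only on $[z]\in\C P^{n-1}$. Near $\partial B_1$ these functions commute with $|z|^2$.

The manifold $M\setminus\overline B_1$ is simply connected, and $B_2\setminus\overline B_1$ is connected. Hence there is a homotopy $\gamma_t:A\to M$, stationary near $\partial A$, such that $\gamma_t^{-1}(\overline B_1)=\partial A$ for all $t$ and $\gamma_1(A)\subset B_2$. As $\dim M\geq4$, general position allows us to assume that $\gamma_t$ is a smooth isotopy of embeddings.

Consider the covector field $\xi_t:=-\omega(\partial_t\gamma_t,\cdot)$ along $\gamma_t$. Let $h_t:A\to\R$ be a primitive of $\gamma_t^*\xi_t$, depending smoothly on $t$. It is locally constant near $\partial A$. Put $F_t:=\sum_{y\in\partial A}h_t(y)\,u_y$. The function $h_t-F_t\circ\gamma_t$ and the covector field $\xi_t-dF_t$ vanish near $\partial A$, and the differential of the former is the pullback of the latter. Using tubular neighborhoods of the arcs, we find a smooth family of functions $F'_t$ on $M$, vanishing near $\overline B_1$, that have these values and these differentials along $\gamma_t$.

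The Hamiltonian $H_t:=F_t+F'_t$ satisfies $dH_t=\xi_t$ along $\gamma_t$. Therefore $\varphi_H^t\circ\gamma_0=\gamma_t$. Moreover, $H_t$ commutes with $|z|^2$ near $\partial B_1$, so its flow preserves $B_1$. It follows that $\varphi^1_H(G)\subset B_1\cup\gamma_1(A)\subset B$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:soft}]
By Lemma~\ref{lem:graph}, the graph of the complex lies in a Hamiltonian image of $B$, which is a soft open set. Now add the cells one at a time, using Lemma~\ref{lem:cell}.
\end{proof}

Finally, we construct the commuting families.

\begin{proof}[Proof of Lemma~\ref{lem:family}]
On a toric manifold, take the components of the moment map. The fibers are isotropic tori. With the product cell structure, ordered by dimension, they are isotropic complexes.

For a manifold $M$ with integral periods, not necessarily connected, we use induction on the dimension. In dimension zero take all functions. In positive dimension let $D,\Delta,\pr$ and $s$ be as in Theorem~\ref{thm:giroux}, and let $\cA_D$ be a family on $D$ given by the induction hypothesis. Define $\cA$ to consist of the functions
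\[
\chi(s)\cdot\pr^*F,\qquad \chi\in C_c^\infty((0,1]),\quad F\in\cA_D\cup\{1\},
\]
extended by zero over $\Delta$. They commute by (\ref{eq:disc_bundle}). The fibers of $\cA$ are $\Delta$ and the sets $\{s=c\}\cap\pr^{-1}(X)$, where $0<c\leq1$ and $X$ is a fiber of $\cA_D$. For $c=1$ this set is $X$ itself. We check the other two kinds of fibers.

\begin{enumerate}
\item \underline{The skeleton $\Delta$}: Order the zeros of the Liouville field by non-decreasing value of $\phi$, and let $W_1,W_2,\dots$ be their stable manifolds. The set $\overline W_j\setminus W_j$ lies in the stable manifolds of zeros with smaller value of $\phi$. Hence each union $W_1\cup\dots\cup W_j$ is compact. Every non-constant orbit in $\Delta$ converges to zeros at both ends. Let $G$ be the graph formed by all the zeros, all the one-dimensional $W_j$, and one non-constant orbit from each $W_j$ of dimension $k\geq2$. For the latter $W_j$, the flow identifies $W_j\setminus G$ with $(S^{k-1}\setminus\{\mathrm{pt}\})\times\R\cong\R^k$. These cells, in the given order, make $\Delta$ an isotropic complex.

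\item \underline{The fibers with $0<c<1$}: Let $\varpi:\{s=c\}\to D$ be the restriction of $\pr$. It is a circle bundle, and $\omega$ restricts to $c\,\varpi^*(\omega|_D)$ on its total space. So preimages of isotropic submanifolds are isotropic. Write $X=G\sqcup C_1\sqcup\dots\sqcup C_l$, and choose a continuous section $\nu$ of $\varpi$ over $G$ that is smooth along the edges. The union of $\nu(G)$ and the circles over the vertices is a graph. For each edge $E$, add the cell $\varpi^{-1}(E)\setminus\nu(E)\cong\R^2$. Then, for $j=1,\dots,l$, trivialize the bundle over $C_j$ and add the cell $C_j\times\{\mathrm{pt}\}$, followed by the cell $C_j\times(S^1\setminus\{\mathrm{pt}\})$. All partial unions are compact, so $\varpi^{-1}(X)$ is an isotropic complex.\qedhere
\end{enumerate}
\end{proof}

\begin{thebibliography}{HHO23}

\bibitem[Bir01]{Bi} P.~Biran. Lagrangian barriers and symplectic embeddings. \emph{Geom. Funct. Anal.} 11 (2001), 407--464.

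\bibitem[BLT20]{BLT} L.~Buhovsky, A.~Logunov and S.~Tanny. Poisson brackets of partitions of unity on surfaces. \emph{Comment. Math. Helv.} 95 (2020), 247--278.

\bibitem[BT22]{BT} L.~Buhovsky and S.~Tanny. A local-to-global inequality for spectral invariants and an energy dichotomy for Floer trajectories. arXiv:2212.01872.

\bibitem[EPZ07]{EPZ} M.~Entov, L.~Polterovich and F.~Zapolsky. Quasi-morphisms and the Poisson bracket. \emph{Pure Appl. Math. Q.} 3 (2007), 1037--1055.

\bibitem[Gir17]{Gi} E.~Giroux. Remarks on Donaldson's symplectic submanifolds. \emph{Pure Appl. Math. Q.} 13 (2017), 369--388. Numbering as in arXiv:1803.05929.

\bibitem[Gro83]{Gr} M.~Gromov. Filling Riemannian manifolds. \emph{J. Differential Geom.} 18 (1983), 1--147.

\bibitem[Gut17]{Gu} L.~Guth. Volumes of balls in Riemannian manifolds and Uryson width. \emph{J. Topol. Anal.} 9 (2017), 195--219.

\bibitem[HHO23]{HHO} P.~Haim-Kislev, R.~Hind and Y.~Ostrover. On the existence of symplectic barriers. arXiv:2301.01822.

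\bibitem[Ish15]{Is} S.~Ishikawa. Spectral invariants of distance functions. arXiv:1507.02760.

\bibitem[LP17]{LP} F.~Lalonde and J.~Payette. Smooth covers on symplectic manifolds. arXiv:1701.05966.

\bibitem[Nab22]{Na} A.~Nabutovsky. Linear bounds for constants in Gromov's systolic inequality and related results. \emph{Geom. Topol.} 26 (2022), 3123--3142.

\bibitem[OS24]{OS} E.~Opshtein and F.~Schlenk. Liouville polarizations and the rigidity of their Lagrangian skeleta in dimension 4. arXiv:2407.09408.

\bibitem[Pap20]{Pap} P.~Papasoglu. Uryson width and volume. \emph{Geom. Funct. Anal.} 30 (2020), 574--587.

\bibitem[Pay18]{Pay} J.~Payette. The Poisson bracket invariant on surfaces. arXiv:1803.09741.

\bibitem[Pol12]{Po12} L.~Polterovich. Quantum unsharpness and symplectic rigidity. \emph{Lett. Math. Phys.} 102 (2012), 245--264.

\bibitem[Pol14]{Po14} L.~Polterovich. Symplectic geometry of quantum noise. \emph{Comm. Math. Phys.} 327 (2014), 481--519.

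\bibitem[Sch14]{Sch} R.~Schneider. \emph{Convex Bodies: The Brunn--Minkowski Theory}. Second edition, Cambridge University Press, 2014.

\bibitem[Sey15]{Se} S.~Seyfaddini. Spectral killers and Poisson bracket invariants. \emph{J. Mod. Dyn.} 9 (2015), 51--66.

\bibitem[SL19]{SL} K.~Shi and G.~Lu. The Poisson bracket invariant for open covers consisting of topological disks on surfaces. arXiv:1905.07939.

\bibitem[Tan21]{Ta} S.~Tanny. A max inequality for spectral invariants of disjointly supported Hamiltonians. arXiv:2102.07487.

\bibitem[Ush10]{Us} M.~Usher. The sharp energy-capacity inequality. \emph{Commun. Contemp. Math.} 12 (2010), 457--473.

\end{thebibliography}

\end{document}
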